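\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\mathbf E}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathcal M}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\av}{\operatorname{av}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\title[Hyperbolic--parabolic limit of asymmetric exclusion]{Hyperbolic--parabolic hydrodynamic limit of the asymmetric exclusion process in dimension two and higher}
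\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the asymmetric simple exclusion process with finite range jumps and nonzero drift in dimension $d\ge2$. Time and the drift direction are scaled by $N^2$, and the transversal directions by $N$. We prove that the density converges, before and after shocks appear, to the kinetic solution of
$\p_tu+\p_1(u(1-u))=\dv'(D(u)\nabla'u)$, where primes refer to the transversal variables. The diffusive limit of Landim, Sued and Valle \cite{LSV} requires $d\ge3$ and a profile that is constant along the drift; we need neither assumption. We first prove a Liouville theorem for the generator. It solves the transversal cell problem also for $d=2$, where the diffusivity along the drift is infinite. We then obtain a kinetic formulation by comparison with the stationary states, and identify the limit by contraction.
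\end{abstract}

\maketitle

\section{Introduction}

We study the large scale behavior of the asymmetric simple exclusion process, the Markov process on configurations $\eta\in\{0,1\}^{\Z^d}$ with generator
\begin{equation}\label{gen}
\LL f(\eta)=\sum_{x,z}p(z)\,\eta(x)(1-\eta(x+z))\,[f(\eta^{x,x+z})-f(\eta)].
\end{equation}
Here $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged, and $p$ is a finitely supported probability with drift $\gamma=\sum_z zp(z)\neq0$. The example to keep in mind is the totally asymmetric process in the plane,
\begin{equation}\label{model}
d=2,\qquad p(e_1)=p(e_2)=\tfrac12 .
\end{equation}
The Bernoulli product measures $\nu_\rho$, $0\le\rho\le1$, are stationary. The initial law will be well prepared, that is, a product measure with slowly varying density.

When space and time are both scaled by $N$, Rezakhanlou \cite{R} proved that the density converges to the entropy solution of $\p_tu+\gamma\cdot\nabla F(u)=0$, where $F(u)=u(1-u)$. In that limit, distinct lines parallel to $\gamma$ do not interact. They exchange mass only at times of order $N^2$.

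Much less is known about this exchange. For $d\ge3$, Esposito, Marra and Yau \cite{EMY} treated small perturbations of a constant profile, and Landim, Olla and Yau \cite{LOY} found the first order correction to the Euler limit. The closest result to ours is due to Landim, Sued and Valle \cite{LSV}. For $d\ge3$, on the torus of side $N$, and for a profile that is constant along $\gamma$, they obtain a nonlinear diffusion equation. The analogue for zero-range processes, whose current has a gradient structure, is in \cite{BKL}.

The results for exclusion concern smooth solutions, and they rest on the fluctuation--dissipation equation of Landim and Yau \cite{LY}, which is proved for $d\ge3$. For $d=2$ the process is superdiffusive along the drift \cite{LQSY,Y}, so this equation cannot hold for the full current. Two questions remain, and as far as we know both have been open. Is there a transversal diffusion equation in dimension two? And what is the limit at times of order $N^2$ when the profile varies along the drift, so that shocks form?

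We answer both. On a torus of length $N^2$ along the drift and $N$ across it, for every $d\ge2$ and every measurable initial profile, the density converges for all times to the kinetic solution of
\begin{equation}\label{pde}
\p_tu+\p_1F(u)=\dv'\big(D(u)\nabla'u\big)\qquad\text{in }(0,\infty)\times\T^d .
\end{equation}
Here $X=(X_1,X')\in\T^d$, primes denote derivatives in $X'$, and $D$ is a continuous positive definite matrix determined by a cell problem.

Our use of kinetic solutions follows Patrizi's homogenization of a porous-medium type equation \cite{P}, which builds on \cite{LPT,CP,D}. In that work the solution is compared with a one-parameter family of microscopic stationary solutions, and the parameter becomes a kinetic variable. A Liouville theorem removes the fast variable, and the contraction argument for kinetic solutions identifies the limit. In our setting the stationary solutions are the measures $\nu_\rho$, and the fast variable is the particle configuration.

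Two new difficulties appear. First, the operator in the fast variable is not self-adjoint, and no sector condition is available for $d=2$. We prove the Liouville theorem (Theorem \ref{liouville}) by cutting off the Fourier--Walsh expansion according to the width of the index set. In two dimensions this loses a factor $\sqrt{\log r}$ at width $r$, which is small enough to be absorbed. Second, the entropy does not control oscillations along the drift. We exclude them by a variance bound and a cubic identity for the Burgers flux.

Several other tools are borrowed. The correctors follow the nongradient method of Varadhan \cite{V}, and the Fourier--Walsh calculus is that of \cite{LY}. The role of our Liouville theorem is close to that of the relaxed sector condition of \cite{HTV}. The entropy and coupling estimates go back to \cite{GPV,L,R}, and the cubic identity is of the type used in \cite{GP,GJO}. The passage from order preservation to entropy inequalities is in the spirit of \cite{CM}, and the use of bounded variation is in the spirit of \cite{VH}.

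\subsection{Organization of the paper}
Section \ref{s2} contains a formal derivation of \eqref{pde} and the statement of the main result, Theorem \ref{main}. In Section \ref{s3} we prove the estimates on the particle system and the Liouville theorem, and we construct $D$. Section \ref{s4} treats the kinetic formulation of \eqref{pde}. Theorem \ref{main} is proved in Section \ref{s5}.

\section{Main result}\label{s2}

\subsection{The ansatz}
We begin with the scaling. After relabeling the coordinates, $\gamma_1\ne0$. For $z=(z_1,z')\in\R^d$ put
\[
z^\perp=(z_2^\perp,\dots,z_d^\perp)=z'-z_1\gamma'/\gamma_1,\qquad\text{so that }\gamma^\perp=0.
\]
Let $b_N$ be the componentwise integer part of $N^2\gamma$. Let $\Lambda_N$ be the quotient of $\Z^d$ by the lattice generated by $b_N,Ne_2,\dots,Ne_d$. It has of the order of $N^{d+1}$ sites, and $\av_x$ denotes the average over $x\in\Lambda_N$. The linear map $\Pi$ with $\Pi b_N=e_1$ and $\Pi(Ne_i)=e_i$, $i\ge2$, sends $\Lambda_N$ into $\T^d=\R^d/\Z^d$, and
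\begin{equation}\label{Pi}
\Pi z=\Big(\frac{z_1}{\gamma_1N^2},\frac{z^\perp}{N}\Big)+O(|z|N^{-3}).
\end{equation}
We identify functions on $\Lambda_N$ with periodic functions on $\Z^d$, and also with functions on $\T^d$ that are constant on the cells $\Pi(x+[0,1)^d)$.

We write $\eta_t$ for the process on $\{0,1\}^{\Lambda_N}$ with generator $N^2\LL$. A function is \emph{local} if it depends on finitely many coordinates. For such a function, $\tau_xf(\eta)=f(\eta(x+\cdot))$, and $\tilde f(\rho)=\int f\,d\nu_\rho$ is a polynomial in $\rho$. Set
\[
J_z=\eta(0)(1-\eta(z)),\qquad W_i=\sum_zp(z)z_i^\perp J_z,\qquad \Sigma=\frac12\sum_zp(z)\,z^\perp\otimes z^\perp .
\]
The indices $i,j$ always run over $2,\dots,d$. For smooth $G$, Taylor's formula gives
\begin{equation}\label{taylor}
\begin{split}
N^2\LL\av_xG(\Pi x)\eta(x)=\av_x\Big[&\p_1G\sum_zp(z)\frac{z_1}{\gamma_1}\tau_xJ_z+N\sum_i\p_iG\,\tau_xW_i\\
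&+\frac12\sum_{z,i,j}p(z)z_i^\perp z_j^\perp\p_i\p_jG\,\tau_xJ_z\Big]+O(N^{-1}),
\end{split}
\end{equation}
where the derivatives of $G$ are evaluated at $\Pi x$.

The rest of this subsection is only motivation. If the law near $x$ is close to $\nu_{u(t,\Pi x)}$, the first and third terms in \eqref{taylor} become $F(u)\p_1G$ and $F(u)\sum\Sigma_{ij}\p_i\p_jG$. The second term carries a factor $N$, while $\tilde W_i=0$. Its limit therefore depends on the correction of order $1/N$ to the local law. Suppose that we could solve the cell problem
\[
W_i=\LL g+\sum_y(h_y-\tau_yh_y)
\]
with local functions $g$ and $h_y$. Then $N\LL g$ would be a time derivative of size $1/N$, and the last sum would produce a flux proportional to $\nabla'u$. This leads to \eqref{pde}. We shall solve the cell problem up to an error that the entropy controls.

\subsection{Assumptions and main result}
We assume the following.
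\begin{itemize}
\item[(H1)] $p$ is a probability on $\Z^d\setminus\{0\}$ supported in $[-R,R]^d$, and its support generates the group $\Z^d$.
\item[(H2)] $d\ge2$ and $\gamma_1\ne0$.
\item[(H3)] $u_0:\T^d\to[0,1]$ is measurable. The variables $\eta_0(x)$, $x\in\Lambda_N$, are independent, and $\E\eta_0(x)$ is the mean of $u_0$ on the cell of $x$.
\end{itemize}
By (H1), $\Sigma$ is positive definite.

For local functions, write $f\equiv f'$ if $f-f'$ is a finite sum of terms $h-\tau_yh$ with $h$ local, and put $\pair{f}{f'}_\rho=\sum_x\Cov_{\nu_\rho}(f,\tau_xf')$. Let $\mathcal B=\{z\in\Z^d:0<|z|_\infty\le2R+1\}$. A \emph{flow} is a family $\phi=(\phi_z)_{z\in\mathcal B}$ of local functions with $\phi_z(\eta^{0,z})=-\phi_z(\eta)$. We set $\|\phi\|_\rho^2=\sum_z\int\phi_z^2\,d\nu_\rho$. A \emph{corrector} for $W_i$ is a pair $(g,\phi)$, with $g$ local and $\phi$ a flow, such that
\[
W_i\equiv\LL g+\sum_z\phi_z .
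\]

\begin{prop}\label{propD}
Assume \textup{(H1)} and \textup{(H2)}. For each $\rho\in(0,1)$ and each $i$ there are correctors $(g_i^n,\phi_i^n)$ for $W_i$ with $\|\phi_i^n\|_\rho\to0$. The limit
\[
\kappa_{ij}(\rho)=-\lim_{n\to\infty}\pair{g_i^n}{W_j}_\rho
\]
exists and does not depend on their choice. The matrix
\begin{equation}\label{defD}
D(\rho)=\Sigma+\frac{\kappa(\rho)+\kappa(\rho)^T}{2F(\rho)}
\end{equation}
extends continuously to $[0,1]$, and $\Sigma\le D(\rho)\le\Sigma+CF(\rho)\,\mathrm{Id}$. For $0<\rho<1$ and $\xi\in\R^{d-1}$, we have $\xi\cdot D(\rho)\xi>\xi\cdot\Sigma\xi$ if and only if $(p(z)-p(-z))\,\xi\cdot z^\perp\ne0$ for some $z$.
\end{prop}

For the model \eqref{model} this gives $D(0)=D(1)=\frac12$ and $D>\frac12$ on $(0,1)$, so the diffusion is nonlinear. Kinetic solutions are defined in Definition \ref{defkin}.

\begin{thm}\label{main}
Assume \textup{(H1)--(H3)}, and let $D$ be given by \eqref{defD}. Equation \eqref{pde} has a unique kinetic solution $u$ with $u(0)=u_0$. For every $T>0$, $G\in C(\T^d)$ and local $f$, as $N\to\infty$,
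\begin{gather}
\sup_{t\le T}\|\E\eta_t-u(t)\|_{L^1(\T^d)}\to0,\label{m1}\\
\sup_{t\le T}\E\Big|\av_xG(\Pi x)\eta_t(x)-\int_{\T^d}G\,u(t)\,dX\Big|^2\to0,\label{m2}\\
\int_0^T\E\Big|\av_xG(\Pi x)\tau_xf(\eta_t)-\int_{\T^d}G\,\tilde f(u(t))\,dX\Big|\,dt\to0.\label{m3}
\end{gather}
\end{thm}

\begin{rem}\rm
If $u_0$ does not depend on $X_1$, neither does $u$, and \eqref{pde} is uniformly parabolic. This is the regime of \cite{LSV}, here on the elongated torus $\Lambda_N$ instead of the cubic one, and including $d=2$. If $u_0$ depends only on $X_1$, then $u$ is the entropy solution of the Burgers equation.
\end{rem}

\section{Preliminary results}\label{s3}
Throughout, $N$ is large, and $C$ denotes constants that may depend on $p$ and $T$.

\subsection{Coupling and entropy}
Attach to each pair $(x,z)$ a Poisson clock of rate $N^2p(z)$. When it rings, apply the map $T_{x,z}$ that moves a particle from $x$ to $x+z$ whenever this is possible. Two processes driven by the same clocks are called \emph{coupled}.

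A \emph{discrepancy} of $(\eta,\xi)$ is a site where $\eta-\xi\ne0$, and two discrepancies are \emph{opposite} if the signs differ. The map $T_{x,z}$ preserves the order of configurations. It lowers the number of discrepancies by two if $x$ and $x+z$ are opposite discrepancies, and leaves this number unchanged otherwise.

\begin{lem}\label{conc}
Let $\eta_0$ have a product law. Let $V$ take values in a Euclidean space and change by at most $\lambda$ when one coordinate is flipped. Then
\[
\E|V(\eta_t)-\E V(\eta_t)|^2\le(1+4tN^2)\,|\Lambda_N|\,\lambda^2 .
\]
\end{lem}

\begin{proof}
Let $P_t$ be the semigroup. By coupling, $P_sV$ has the same property as $V$. The Efron--Stein inequality bounds the variance of $P_tV(\eta_0)$ by $|\Lambda_N|\lambda^2$. The martingale $s\mapsto P_{t-s}V(\eta_s)$ has jumps of size at most $2\lambda$, which occur at rate at most $N^2|\Lambda_N|$.
\end{proof}

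In the rest of this subsection the initial laws are arbitrary. Let $f_t$ be the density of the law of $\eta_t$ with respect to $\nu_{1/2}$, and put
\[
I_{x,y}(t)=\int\Big(\sqrt{f_t(\eta^{x,y})}-\sqrt{f_t(\eta)}\Big)^2d\nu_{1/2},\qquad
\bE V=\frac1T\int_0^T\av_x\E\,\tau_xV(\eta_t)\,dt .
\]
The averaged law $\bE$ is translation invariant, and
\begin{equation}\label{stat}
|\bE\,\LL V|\le 2\|V\|_\infty/(TN^2).
\end{equation}

\begin{lem}\label{entropy}
For all $z\in\Z^d$,
\begin{equation}\label{dir}
N^2\int_0^\infty\av_xI_{x,x+z}(t)\,dt\le C|z|^2 .
\end{equation}
If $V(\eta^{x,y})=-V(\eta)$, then
\begin{equation}\label{odd}
|\E V(\eta_t)|^2\le I_{x,y}(t)\,\E V(\eta_t)^2,\qquad |\bE V|\le C\frac{|x-y|}N(\bE V^2)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
The entropy $\int f_t\log f_t\,d\nu_{1/2}$ lies between $0$ and $|\Lambda_N|\log2$. By the standard entropy production inequality \cite[Appendix 1]{KL}, it decreases at rate at least $\frac{N^2}2\sum_{x,z}p(z)I_{x,x+z}$. This gives \eqref{dir} when $p(z)>0$. By (H1), a general transposition $(x,x+z)$ is a product of at most $C|z|$ transpositions of sites that differ by an element of the support of $p$. Since $\nu_{1/2}$ is invariant under transpositions, the triangle inequality gives \eqref{dir}.

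For \eqref{odd}, write $\E V(\eta_t)=\frac12\int V(\eta)(f_t(\eta)-f_t(\eta^{x,y}))\,d\nu_{1/2}$, factor the difference of squares, and use the Cauchy--Schwarz inequality. The second bound follows by averaging and \eqref{dir}.
\end{proof}

\begin{lem}\label{block}
Let $k,k'$ be probabilities on $\Z^d$ supported in the same cube of side $\ell\in[1,N/2]$. For every local $f$,
\[
\bE\Big[\sum_yk(y)\tau_yf-\tilde f\Big(\sum_yk'(y)\eta(y)\Big)\Big]^2\le C_f\Big(\frac\ell N+\|k\|_\infty+\|k'\|_\infty\Big).
\]
\end{lem}

\begin{proof}
By linearity we may assume that $f$ is a product of $n$ distinct occupation variables, so that $\tilde f(\rho)=\rho^n$. Call the two terms in the bracket $V$ and $V'$. Each of $V^2$, $VV'$ and $V'^2$ is a convex combination of products of $2n$ occupation variables. Products with a repeated site have total weight at most $C_f(\|k\|_\infty+\|k'\|_\infty)$. Any two of the other products differ by at most $2n$ transpositions of length at most $C_f\ell$. By \eqref{odd}, their expectations differ by at most $C_f\ell/N$. Now expand $(V-V')^2$.
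\end{proof}

The next lemma adapts Liggett's ordering argument \cite[Chapter VIII]{L} to the weak irreducibility assumed in (H1).

\begin{lem}\label{order}
Let $\eta_t$ and $\xi_t$ be coupled. Let $E_y$ be the event that $0$ and $y$ are opposite discrepancies. For every $y\in\Z^d$, the space-time averaged probability of $E_y$ tends to $0$ as $N\to\infty$.
\end{lem}

\begin{proof}
Let $\mu$ be a weak limit of the averaged joint laws. It is translation invariant, and its first marginal is exchangeable by \eqref{odd}. Counting discrepancies gives $\mu(E_z)=0$ when $p(z)>0$. As in \eqref{stat}, $\mu$ annihilates the coupled generator applied to local functions. Hence, if a local event is $\mu$-null, so is its preimage under $T_{x,z}$ whenever $p(z)>0$.

We argue by induction on the word length $n$ of $y$ with respect to $\pm\operatorname{supp}p$. The cases $n\le1$ are settled, so let $n\ge2$. Replacing $y$ by $-y$ if necessary, there is $z$ with $p(z)>0$ such that $y+z$ has length $n-1$. It suffices to bring almost every configuration of $E_y$, by finitely many rings, into $E_{y+z}$ or into a translate of $E_z$.

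On $E_y$ the configuration $\eta$ has a hole. By exchangeability, there is almost surely a first $k\ge1$ such that $y+kz$ is not occupied in both configurations. Ringing the bonds $(y+(k-1)z,y+kz),\dots,(y+z,y+2z)$ in this order carries the content of $y+kz$ to $y+z$. If $y+kz=0$, then $y$ and $y+z$ are now opposite discrepancies. Otherwise the sites $0$ and $y$ have not been touched. If $y+z$ is now a discrepancy, it is opposite to one of them. If it is empty in both configurations, ringing $(y,y+z)$ leads to $E_{y+z}$.
\end{proof}

\subsection{A Liouville theorem}\label{sliou}
Fix $\rho\in(0,1)$ and write $F=F(\rho)$. Let $\omega_x=(\eta(x)-\rho)/\sqrt F$. The functions $\Psi_A=\prod_{x\in A}\omega_x$, with $A\subset\Z^d$ finite, form an orthonormal basis of $L^2(\nu_\rho)$.

Let $p_s$ and $p_a$ be the even and odd parts of $p$. For $x\in A$ and $y\notin A$, put $A^{x,y}=(A\setminus x)\cup y$. A pair of sites $\{x,y\}$ contributes
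\[
[p_s(y-x)+p_a(y-x)(\eta(x)-\eta(y))]\,[f(\eta^{x,y})-f(\eta)]
\]
to $\LL f$. Using $\omega_x^2=1+(1-2\rho)F^{-1/2}\omega_x$ and $\sum_{x\in A,y\notin A}p_a(y-x)=0$, we obtain
\begin{equation}\label{dual}
\begin{split}
\LL\Psi_A=\sum_{x\in A,\,y\notin A}\Big\{&p_s(y-x)(\Psi_{A^{x,y}}-\Psi_A)-(1-2\rho)p_a(y-x)\Psi_{A^{x,y}}\\
&+2\sqrt F\,p_a(y-x)(\Psi_{A\cup y}-\Psi_{A\setminus x})\Big\}.
\end{split}
\end{equation}

Let $\X_n$ be the set of $n$-point subsets of $\Z^d$ modulo translations, and let $\X=\bigcup_{n\ge1}\X_n$. Functions on $\X$ are viewed as translation invariant functions of sets, and $\langle\cdot,\cdot\rangle$ is the pairing of $\ell^2(\X)$. For a local function $f=\sum f_A\Psi_A$, put $\bar f(A)=\sum_xf_{A+x}$. Then $\pair f{f'}_\rho=\langle\bar f,\bar f'\rangle$. Moreover, $f\equiv0$ if and only if $f_\emptyset=0$ and $\bar f=0$. Since $\tilde\Psi_A(\rho')=((\rho'-\rho)/\sqrt F)^{|A|}$,
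\begin{equation}\label{zerosum}
\tilde f=0\text{ on }[0,1]\quad\Longrightarrow\quad\sum_{A\in\X_n}\bar f(A)=0\ \text{ for every }n\ge1 .
\end{equation}
This applies to $f=W_i$, and to $f=\LL g$ for every local $g$.

A \emph{move} is a triple $(A,x,y)$ with $x\in A$, $y\notin A$ and $y-x\in\mathcal B$, taken modulo translations. For a move we put $\delta v=v(A^{x,y})-v(A)$. Define
\[
\EE(v)=\frac12\sum_{\rm moves}p_s(y-x)(\delta v)^2 .
\]
The moves with $y-x=z$ contribute $\sum_{A\ni0,\,A\not\ni z}(v(A^{0,z})-v(A))^2$ to $\sum_{\rm moves}(\delta v)^2$. Decomposing transpositions as in Lemma \ref{entropy} therefore gives
\begin{equation}\label{compare}
\sum_{\rm moves}(\delta v)^2\le C\,\EE(v).
\end{equation}

Let $v,\Theta:\X\to\R$, at least one of them finitely supported, and let $g$ be local with $\bar g=\Theta v$. We claim that
\begin{equation}\label{energy}
\langle v,\overline{\LL g}\rangle=-\frac12\sum_{\rm moves}p_s\,\Theta(A^{x,y})(\delta v)^2+Z_1+Z_2+Z_3,
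\end{equation}
where $p_s$ and $p_a$ are evaluated at $y-x$, and
\begin{gather*}
Z_1=\frac12\sum_{\rm moves}\big((1-2\rho)p_a-p_s\big)\,v(A)\,\delta\Theta\,\delta v,\qquad
Z_2=\frac{1-2\rho}2\sum_{\rm moves}p_a\,\delta\Theta\,v(A)^2,\\
Z_3=2\sqrt F\sum_{\rm moves}p_a\,\big(\Theta(A)-\Theta(A\cup y)\big)\,v(A)\,v(A\cup y).
\end{gather*}
Indeed, in the first line of \eqref{dual} we symmetrize under $(A,x,y)\mapsto(A^{x,y},y,x)$. In the term containing $\Psi_{A\setminus x}$ we use $\sum_{y\notin A}p_a(y-x)=\sum_{y\in A}p_a(x-y)$ and take $A\setminus x$ as the new variable. The choice $\Theta=1$ in \eqref{energy} gives
\begin{equation}\label{dissip}
-\pair g{\LL g}_\rho=\EE(\bar g).
\end{equation}

\begin{thm}\label{liouville}
Let $d\ge2$. Suppose that $v:\X\to\R$ satisfies $\EE(v)<\infty$, and $\langle v,\overline{\LL g}\rangle=0$ for every local $g$. Then $v$ is constant on each $\X_n$.
\end{thm}

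\begin{proof}
By \eqref{zerosum}, we may subtract from $v$ an arbitrary constant on each $\X_n$. Let $e$ range over $\{\pm e_1,\dots,\pm e_d\}$, and define the height and the total width of $A$ by
\[
H_e(A)=\max_{x\in A}x\cdot e,\qquad w(A)=\sum_eH_e(A).
\]
The function $w$ is translation invariant, and its sublevel sets in $\X$ are finite. For large $r\in\{2,4,8,\dots\}$ put
\[
Q_r=\sum_{\substack{\text{moves}\\ r/2\le w(A)\le6r}}(\delta v)^2+\frac1{r^2}\sum_{\substack{A\in\X\\ r/2\le w(A)\le6r}}v(A)^2 .
\]

\smallskip\noindent
\emph{Step 1. The constants can be chosen so that $\sum_rQ_r<\infty$, where only the constant on $\X_2$ depends on $r$.}

The first part of $Q_r$ is summable by \eqref{compare}. Singletons do not contribute to the second part. On $\X_2$ we have $w(\{0,z\})=|z|_1$, and we subtract the mean of $v(\{0,z\})$ over the annulus $r/2\le|z|_1\le6r$. Since $d\ge2$, Poincar\'e's inequality on this annulus bounds the contribution of $\X_2$ by a constant times the first part of $Q_r$.

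Let $n\ge3$. Order $\Z^d$ lexicographically, and let $\mathbb H=\{z:z>0\}$. Each $A\in\X_n$ can be written in exactly one way as
\[
A=A'\cup\{\max A'+z,\ \min A'-z'\},\qquad A'\in\X_{n-2},\quad (z,z')\in\mathbb H\times\mathbb H,
\]
and then $|z|+|z'|\le Cw(A)$. We use Hardy's inequality: for $k\ge3$ and $f:\Z^k\to\R$ with $\sum|\nabla f|^2<\infty$, there is a constant $c$ such that
\[
\sum_z\frac{(f(z)-c)^2}{1+|z|^2}\le C_k\sum|\nabla f|^2 .
\]
By reflection, it holds on $\{z_1\ge1\}\times\{z_1'\ge1\}\subset\Z^{2d}$. It then holds on $\mathbb H\times\mathbb H$, whose remaining points are within two steps of that set. For fixed $A'$, the edges of $\mathbb H\times\mathbb H$ are moves of $A$, and different $A'$ give different moves. Thus there are constants $c(A')$ with
\begin{equation}\label{hardy}
\sum_{n\ge3}\ \sum_{A'\in\X_{n-2}}\ \sum_{z,z'\in\mathbb H}\frac{(v(A)-c(A'))^2}{|z|^2+|z'|^2}\le C\,\EE(v).
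\end{equation}

Suppose that $A''$ is obtained from $A'$ by a move of length one. When $z_1,z_1'\ge3$, the same move can be applied to $A$, and it does not affect the two extreme points. By \eqref{hardy} and \eqref{compare}, the sum of $(c(A')-c(A''))^2/(|z|^2+|z'|^2)$ over these $z,z'$ is finite. Hence $c(A')=c(A'')$. Such moves connect $\X_{n-2}$, so $c(A')$ depends only on $n$. After subtracting it, \eqref{hardy} gives $\sum_{|A|\ge3}v(A)^2/w(A)^2<\infty$. This completes Step 1.

\smallskip\noindent
\emph{Step 2. Two trace inequalities.}

Put
\[
A_e=\{x\in A:x\cdot e\ge H_e(A)-2R\},\qquad M(A)=\sum_e|A_e|\,\mathbf 1_{\{|A_e|\ge2\}} .
\]
Call $A$ \emph{regular} if $M(A)=0$. Let $Y(A)$ be the set of sites $y$ within sup-distance $R$ of $A$ such that $y\cdot e>H_e(A)$ for some $e$. Then $\sum_e|A_e|+|Y(A)|\le C(1+M(A))$. Let $\sum^*$ denote the sum over $A\in\X$ with $3r/4\le w(A)\le3r$. We claim that
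\begin{gather}
\sum\nolimits^*M(A)\,v(A)^2\le Cr\,Q_r,\label{tr1}\\
\sum\nolimits^*\mathbf 1_{\{M(A)=0\}}\sum_{y\in Y(A)}v(A\cup y)^2\le C(\log r)\,Q_r.\label{tr2}
\end{gather}

To prove \eqref{tr1}, take $(A,e,x)$ with $x\in A_e$ and $|A_e|\ge2$. Let $A^{(0)}=A$, and for $1\le k\le r$ let $A^{(k)}$ be obtained from $A$ by replacing $x$ with $x+(2R+k)e$. Consecutive sets differ by a move, and all of them have width in $[r/2,6r]$. Also
\[
v(A)^2\le\frac2r\sum_{k=1}^rv(A^{(k)})^2+2r\sum_{k=1}^r\big(v(A^{(k)})-v(A^{(k-1)})\big)^2 .
\]
For $k\ge1$, the displaced point is the unique highest point of $A^{(k)}$ in direction $e$. So $A^{(k)}$ and $e$ determine $A\setminus x$ and the line $x+\Z e$. Since $|A_e|\ge2$, we have $|x\cdot e-H_e(A\setminus x)|\le2R$, which leaves at most $4R+1$ choices for $(x,k)$. Each set and each move is therefore used a bounded number of times, and summation gives \eqref{tr1}.

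For \eqref{tr2} we use the following standard inequality on the square $\{0,\dots,r\}^2$:
\[
f(0,0)^2\le C\log r\sum|\nabla f|^2+Cr^{-2}\sum f^2 .
\]
It follows from Poincar\'e's inequality by comparing the means over successive dyadic squares. Given a regular $A$ and $y\in Y(A)$, choose $e$ with $y\cdot e>H_e(A)$, and a coordinate direction $e'\perp e$. Apply the inequality to $f(k,l)=v(A\cup\{y+ke+le'\})$. These sets have width in $[r/2,6r]$. The added point is the unique highest one in direction $e$, so each of these sets, together with $e$, determines $A$. As $|Y(A)|\le C$, the multiplicities are again bounded, and \eqref{tr2} follows.

\smallskip\noindent
\emph{Step 3. The energy estimate.}

Let $\theta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Use \eqref{energy} with $\Theta(A)=\theta(w(A)/r)$. Its left side vanishes by hypothesis. In $Z_1,Z_2,Z_3$ only moves with $|y-x|_\infty\le R$ occur. For these moves the increments of $\Theta$ are $O(1/r)$. They vanish unless $x\in\bigcup_eA_e$ and the sets involved have width in $[3r/4,3r]$. By \eqref{tr1},
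\[
|Z_1|\le CQ_r+\frac C{r^2}\sum\nolimits^*(1+M(A))\,v(A)^2\le CQ_r .
\]

Consider $Z_2$, and let $A$ be regular. A point $x\in\bigcup_eA_e$ can jump by any $z$ with $|z|_\infty\le R$, and this jump changes $w$ by $z\cdot\sum_{e:A_e=\{x\}}e$. Summing over $x$ gives $z\cdot\sum_ee=0$. The first order terms therefore cancel, and $\sum_{x,y}p_a\,\delta\Theta=O(r^{-2})$. If $A$ is not regular, this sum is $O(M(A)/r)$. By \eqref{tr1}, $|Z_2|\le CQ_r$.

In $Z_3$ only $y\in Y(A)$ contributes, so
\[
|Z_3|\le\frac Cr\sum_A\sum_{y\in Y(A)}|v(A)|\,|v(A\cup y)|,
\]
where both $A$ and $A\cup y$ have width in $[3r/4,3r]$. By \eqref{tr2} and the Cauchy--Schwarz inequality, the regular $A$ contribute at most $C\sqrt{\log r}\,Q_r$. For the other $A$ we use $|Y(A)|\le CM(A)$. The set $B=A\cup y$ is not regular either, and it arises from at most $2d$ pairs $(A,y)$. Applying \eqref{tr1} to both factors bounds this contribution by $CQ_r$.

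We have shown that
\[
\sum_{\text{moves}:\ w(A^{x,y})\le r}p_s(y-x)(\delta v)^2\le C\sqrt{\log r}\;Q_r .
\]
Since $\sum_mQ_{2^m}<\infty$ and $\sum_mm^{-1/2}=\infty$, the right side tends to $0$ along a subsequence. Thus $\EE(v)=0$, and \eqref{compare} finishes the proof.
\end{proof}

\subsection{The diffusion matrix}
We keep the notation of Section \ref{sliou}. The constants below do not depend on $\rho$.

\begin{proof}[Proof of Proposition \ref{propD}]
The local functions that are odd under the transposition $(0,z)$ are spanned by the orthogonal family $\Psi_A-\Psi_{A^{0,z}}$, where $0\in A$ and $z\notin A$. Since moves connect each $\X_n$, the functions $\overline{\sum_z\phi_z}$, with $\phi$ a flow, are exactly the finitely supported functions with zero sum on every $\X_n$. By \eqref{zerosum}, every local $f$ with $\tilde f=0$ satisfies $f\equiv\sum_z\phi_z$ for some flow. By \eqref{compare} and the Cauchy--Schwarz inequality, for every local $g$ and every flow $\phi$,
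\begin{equation}\label{cs}
\Big|\pair g{\textstyle\sum_z\phi_z}_\rho\Big|\le C\,\EE(\bar g)^{1/2}\|\phi\|_\rho .
\end{equation}
Because $\gamma^\perp=0$, we have $W_i\equiv-F\sum_zp(z)z_i^\perp\Psi_{\{0,z\}}$, and the coefficients in this sum add up to zero. So $W_i$ has a corrector $(0,\phi_i^0)$ with $\|\phi_i^0\|_\rho\le CF$.

Let $\mathcal V$ be the space of flows $\phi$ such that $\sum_z\phi_z\equiv\LL g$ for some local $g$. We claim that $\mathcal V$ is dense in the Hilbert completion of the flows under $\|\cdot\|_\rho$. Let $\psi=(\psi_z)$ be an element of the completion orthogonal to $\mathcal V$. Flows with $\sum_z\phi_z\equiv0$ belong to $\mathcal V$, so the scalar product of $\psi$ with a flow $\phi$ depends only on $\overline{\sum_z\phi_z}$. It is therefore equal to $\langle v,\overline{\sum_z\phi_z}\rangle$ for some $v:\X\to\R$. In particular,
\[
\int\psi_z\,(\Psi_A-\Psi_{A^{0,z}})\,d\nu_\rho=v(A)-v(A^{0,z}),
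\]
and Bessel's inequality gives $\EE(v)<\infty$. Each $\LL g$ is equivalent to the sum of a flow in $\mathcal V$, so $\langle v,\overline{\LL g}\rangle=0$. By Theorem \ref{liouville}, $v$ is constant on each $\X_n$, and hence $\psi=0$. This proves the claim. Approximating $\phi_i^0$ by elements of $\mathcal V$ yields correctors with $\|\phi_i^n\|_\rho\to0$.

If $(g,\phi)$ and $(g',\phi')$ are two correctors for $W_i$, then \eqref{dissip} and \eqref{cs} give $\EE(\bar g-\bar g')^{1/2}\le C\|\phi-\phi'\|_\rho$. Together with \eqref{cs} for $\phi_j^0$, this shows that $\kappa_{ij}(\rho)$ is well defined, and that every corrector for $W_i$ satisfies
\begin{equation}\label{kap}
\big|\kappa_{ij}(\rho)+\pair g{W_j}_\rho\big|\le CF\|\phi\|_\rho .
\end{equation}
The notion of corrector does not involve $\rho$, and $\pair g{W_j}_\rho$ and $\|\phi\|^2_\rho$ are polynomials in $\rho$. So \eqref{kap} shows that $\kappa$ is continuous on $(0,1)$. Taking $(0,\phi_i^0)$ in \eqref{kap} gives $|\kappa|\le CF^2$.

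Finally, let $g^n=\sum_i\xi_ig_i^n$ and $W=\sum_i\xi_iW_i$. By \eqref{dissip} and \eqref{cs},
\[
\xi\cdot\kappa\,\xi=\lim_n\EE(\bar g^n)\ge0 .
\]
This proves the bounds on $D$ and its continuity on $[0,1]$. Suppose that the limit is zero. The adjoint $\LL^*$ is the generator with kernel $p(-\,\cdot)$, so $\LL^*f$ is equivalent to the sum of a flow for every local $f$. By \eqref{cs}, $\pair fW_\rho=\lim_n\pair{\LL^*f}{g^n}_\rho=0$, that is, $\overline W=0$. Conversely, $\overline W=0$ implies $\xi\cdot\kappa\,\xi=0$. It remains to note that $\overline W$ is supported in $\X_2$, with $\overline W(\{0,z\})=-F\,(p(z)-p(-z))\,\xi\cdot z^\perp$.
\end{proof}

\begin{lem}\label{gradient}
Let $(g,\phi)$ be a corrector for $W_i$, and write
\begin{equation}\label{cell}
W_i=\LL g+\sum_z\phi_z+\sum_y(h_y-\tau_yh_y).
\end{equation}
Put $B_j(\rho)=\sum_yy_j^\perp\,\tilde h_y'(\rho)$. Then, for all $\rho\in(0,1)$,
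\[
\Big|B_j(\rho)-2\rho\,\Sigma_{ij}-\frac{\kappa_{ij}(\rho)}{F(\rho)}\Big|\le\frac{C\|\phi\|_\rho}{\sqrt{F(\rho)}} .
\]
\end{lem}

\begin{proof}
Apply to \eqref{cell} the linear functional $\mathfrak m(f)=F^{-1}\sum_xx_j^\perp\Cov_{\nu_\rho}(f,\eta(x))$. Directly, $\mathfrak m(W_i)=-2\rho\Sigma_{ij}$. Since $\tilde h'=F^{-1}\sum_x\Cov_{\nu_\rho}(h,\eta(x))$, we have $\mathfrak m(h-\tau_yh)=-y_j^\perp\tilde h'$. As $\phi_z$ is odd, only $x=z$ contributes to $\mathfrak m(\phi_z)$, so $|\mathfrak m(\phi_z)|\le C\|\phi\|_\rho/\sqrt F$. Finally,
\[
\LL^*\eta(x)=\sum_zp(z)(\tau_{x+z}J_{-z}-\tau_xJ_{-z}),\qquad J_{-z}\equiv J_z .
\]
A summation by parts gives $\mathfrak m(\LL g)=-F^{-1}\pair g{W_j}_\rho$. We conclude by \eqref{kap}.
\end{proof}

\section{The kinetic formulation}\label{s4}

\subsection{Kinetic solutions}
Let $\M$ be the set of measurable functions $\T^d\to[0,1]$, with the $L^1$ distance. Put $\Phi(u)=\int_0^uD(c)\,dc$ and
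\[
\mathcal P(u)=\p_tu+\p_1F(u)-\sum_{i,j}\p_i\p_j\Phi_{ij}(u).
\]
A \emph{weak solution} of \eqref{pde} is a function $u\in C([0,\infty);\M)$ such that $\nabla'u\in L^2((0,T)\times\T^d)$ for all $T$, and $\mathcal P(u)=0$ in distributions.

Compare a weak solution with the stationary solution $c\in[0,1]$, and set $m(\cdot,c)=-\mathcal P(u\vee c)$. Differentiating in $c$ shows that $\chi_+=\mathbf 1_{\{c<u\}}$ solves the linear equation
\[
\p_t\chi_++F'(c)\,\p_1\chi_+-\sum_{i,j}D_{ij}(c)\,\p_i\p_j\chi_+=\p_cm .
\]
For $\beta\in C^2([0,1])$ and $q_\beta'=\beta'F'$, the chain rule and $\mathcal P(u)=0$ give
\begin{equation}\label{mubeta}
\mu_\beta:=\int_0^1\beta''(c)\,m(\cdot,c)\,dc=-\p_t\beta(u)-\p_1q_\beta(u)+\dv'\big(\beta'(u)D(u)\nabla'u\big).
\end{equation}
The following is the notion of Chen and Perthame \cite{CP}, specialized to \eqref{pde}.

\begin{de}\label{defkin}
A weak solution is a kinetic solution if $m\ge\nabla'u\cdot D(u)\nabla'u\;\delta_u(c)$. This means that, for every convex $\beta\in C^2([0,1])$,
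\begin{equation}\label{kin}
\mu_\beta\ge\beta''(u)\,\nabla'u\cdot D(u)\nabla'u\qquad\text{in }\mathcal D'((0,\infty)\times\T^d).
\end{equation}
\end{de}

The contraction property is due to \cite{CP}. We include the proof because we work on the torus.

\begin{prop}\label{uniq}
If $u$ and $v$ are kinetic solutions, then $\|(u(t)-v(t))_+\|_{L^1}$ is nonincreasing in $t$.
\end{prop}

\begin{proof}
Let $\beta$ be smooth and convex, with $\beta=0$ on $(-\infty,0]$, $\operatorname{supp}\beta''\subset[0,\delta]$ and $\int\beta''=1$. Then $\beta(u-v)$ regularizes $(u-v)_+=\int\mathbf 1_{\{c<u\}}\mathbf 1_{\{c>v\}}\,dc$. Write $u=u(t,X)$ and $v=v(s,Y)$. Take $\varphi=\vartheta(t)\varrho(t-s,X-Y)$, where $0\le\vartheta\in C_c^\infty(0,\infty)$ and $\varrho$ is a mollifier with small support.

Use \eqref{kin} for $u$ with the entropy $\beta(\cdot-v)$, and for $v$ with the entropy $\beta(u-\cdot)$. Add the two inequalities. In the terms containing $\nabla'\varphi$, use $\nabla_X\varphi=-\nabla_Y\varphi$ and integrate by parts in the other variable. With $\sigma=D^{1/2}$, the result is
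\begin{multline*}
\int\beta(u-v)\,\vartheta'\varrho+\int\p_{X_1}\varphi\int_v^u\big(\beta'(c-v)-\beta'(u-c)\big)F'(c)\,dc\\
\ge\int\varphi\,\beta''(u-v)\Big[|\sigma(u)\nabla'u-\sigma(v)\nabla'v|^2-\nabla'u\cdot\mathcal K(u,v)\nabla'v\Big],
\end{multline*}
where $\mathcal K(c,c')=D(c)+D(c')-2\sigma(c)\sigma(c')$. The second term on the left is $O(\delta)$. Moreover,
\[
\int\varphi\,\beta''(u-v)\,\nabla'u\cdot\mathcal K(u,v)\nabla'v=\sum_{i,j}\int\p_{X_i}\p_{Y_j}\varphi\int_0^u\!\!\int_0^v\beta''(c-c')\,\mathcal K_{ij}(c,c')\,dc'\,dc .
\]
This tends to $0$ with $\delta$, because $\mathcal K$ is continuous and vanishes on the diagonal. Hence $\int(u-v)_+\vartheta'\varrho\ge0$. Now let $\varrho$ tend to a Dirac mass.
\end{proof}

\subsection{Order preserving semigroups}
The next proposition reduces \eqref{kin} to properties that can be checked on the particle system.

\begin{prop}\label{semi}
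Let $S_t:\M\to\M$, $t\ge0$, satisfy the following conditions.
\begin{itemize}
\item[(S1)] $S_t$ is an order preserving $L^1$ contraction that fixes the constants.
\item[(S2)] $\|S_tu_0(\cdot+h)-S_tu_0\|_{L^1}\le\|u_0(\cdot+h)-u_0\|_{L^1}$ for all $h$.
\item[(S3)] $t\mapsto S_tu_0$ is a weak solution with initial value $u_0$.
\item[(S4)] $S_{s+t}=S_tS_s$.
\end{itemize}
Then $u(t)=S_tu_0$ is a kinetic solution for every $u_0\in\M$.
\end{prop}

\begin{proof}
Fix $c\in[0,1]$, $s\ge0$ and a smooth $G\ge0$ on $\T^d$, and put $v=u(s)\vee c$. By (S1) and (S4), $S_tv\ge u(s+t)\vee c$. By (S3),
\[
\limsup_{t\downarrow0}\frac1t\int\big(u(s+t)\vee c-u(s)\vee c\big)G\le\int F(v)\p_1G+\sum_{i,j}\Phi_{ij}(v)\p_i\p_jG .
\]
Both $\int(u(s)\vee c)G$ and the right side are continuous in $s$, so this inequality can be integrated. It gives $m(\cdot,c)\ge0$. Hence $\mu_\beta$ is a nonnegative measure for every convex $\beta$.

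Suppose now that $u_0$ is Lipschitz. By (S2), $\p_1u$ is a finite measure on $(0,T)\times\T^d$. Write it as $f\,dt\,dX+\lambda$, with $\lambda$ singular. Let the subscript $\ep$ denote mollification in $X$, and put $r_\ep=F(u)_\ep-F(u_\ep)$. Multiplying the mollified equation by $\beta'(u_\ep)$ gives
\begin{multline*}
-\p_t\beta(u_\ep)-\p_1\big(q_\beta(u_\ep)+\beta'(u_\ep)r_\ep\big)+\dv'\big(\beta'(u_\ep)(D(u)\nabla'u)_\ep\big)\\
=\beta''(u_\ep)\,\nabla'u_\ep\cdot(D(u)\nabla'u)_\ep-\beta''(u_\ep)\,r_\ep\,\p_1u_\ep .
\end{multline*}
As $\ep\to0$, the left side tends to $\mu_\beta$. The first term on the right tends in $L^1$ to the right side of \eqref{kin}. The functions $r_\ep$ are bounded and tend to $0$ almost everywhere, so $r_\ep f_\ep\to0$ in $L^1$. The last term therefore tends to a measure dominated by $C|\lambda|$. Thus $\mu_\beta$ is the right side of \eqref{kin} plus a singular measure. Since $\mu_\beta\ge0$, the singular part is nonnegative, and \eqref{kin} holds.

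For general $u_0$, take Lipschitz $u_0^n\to u_0$ in $\M$. By (S1), $u^n=S_\cdot u_0^n\to u$ in $C([0,T];L^1)$, so the left side of \eqref{kin} passes to the limit. Inequality \eqref{kin} with $\beta(c)=c^2$, together with $D\ge\Sigma$, bounds $\nabla'u^n$ in $L^2$. Hence $\beta''(u^n)^{1/2}D(u^n)^{1/2}\nabla'u^n$ converges weakly in $L^2$ to the same expression in $u$. Weak lower semicontinuity gives \eqref{kin}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}
Put $u^N(t,x)=\E\eta_t(x)$. We shall show that every limit point of the maps $u_0\mapsto u^N(t)$ satisfies (S1)--(S4).

\begin{lem}\label{compact}
Every sequence $N\to\infty$ has a subsequence along which, for all $u_0\in\M$ and $T>0$, $u^N$ converges in $C([0,T];L^1(\T^d))$. The limits $S_tu_0$ satisfy \textup{(S1)}, \textup{(S2)} and $S_0u_0=u_0$.
\end{lem}

\begin{proof}
Couple two initial product laws optimally at each site. This shows that $u_0\mapsto u^N(t)$ is an order preserving $L^1$ contraction. It fixes the constants because $\nu_c$ is stationary. By translation invariance of the dynamics,
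\begin{equation}\label{transl}
\av_x|u^N(t,x+z)-u^N(t,x)|\le\|u_0(\cdot+\Pi z)-u_0\|_{L^1}.
\end{equation}
Insert in \eqref{taylor} the decomposition \eqref{cell} for a corrector with $g=0$. Summation by parts, \eqref{odd} and \eqref{dir} give, for smooth $G$,
\[
\big|\av_xG(\Pi x)\big(u^N(t,x)-u^N(s,x)\big)\big|\le C_G\big(|t-s|+|t-s|^{1/2}\big).
\]
The cells have diameter $O(1/N)$. So these two bounds, with the Kolmogorov--Riesz and Arzel\`a--Ascoli theorems, give relative compactness in $C([0,T];L^1)$. A diagonal argument treats a countable dense set of data, and the contraction property extends the convergence to all of $\M$. Finally, (S2) follows from \eqref{transl}.
\end{proof}

For local $f$, let $f^\ell_t(x)$ be the average of $\tau_{x+y}f(\eta_t)$ over $y\in\{0,\dots,\ell-1\}^d$.

\begin{lem}\label{loceq}
For every $u_0\in\M$ and every local $f$,
\[
\lim_{\ell\to\infty}\limsup_{N\to\infty}\int_0^T\E\,\av_x\big|f_t^\ell(x)-\tilde f(u^N(t,x))\big|\,dt=0 .
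\]
\end{lem}

\begin{proof}
Let $\ep>0$ be small, and let $\alpha_\ep$ be a standard mollifier supported in $[-\ep/2,\ep/2]^d$. Let $\zeta$ be an independent uniform point of $[0,1/N)^d$, and include its average in $\bE$. For $Y\in\R^d$ define
\[
k_Y(x)=\int_{N^{-1}(x+[0,1)^d)}\alpha_\ep(Y'-Y-\zeta)\,dY',\qquad \rho^\ep(Y)=\sum_{x\in\Z^d}k_Y(x)\eta(x),
\]
and
\[
\mathcal J(Y)=\sum_{x,z}k_Y(x)\,p(z)\,z\,\tau_xJ_z .
\]
Under $\bE$ these are smooth, jointly stationary random fields on $\R^d$. Note that $k_Y(x+z)=k_{Y-z/N}(x)$. In this proof $\|\cdot\|$ is the norm of $L^2(\bE)$, and $o(1)$ refers to $N\to\infty$ with the other parameters fixed. By Lemma \ref{block}, for $\ep'\le\ep$,
\begin{equation}\label{tb}
\|\mathcal J-\gamma F(\rho^\ep)\|+\|\rho^\ep-\rho^{\ep'}\|\le C\sqrt\ep+o(1).
\end{equation}

\smallskip\noindent
\emph{Step 1. $\|\nabla\rho^\ep\|\le C+o(1)$, with $C$ independent of $\ep$.}

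For a coordinate vector $e$, let $V=N\sum_xk_0(x)(\eta(x+e)-\eta(x))$. Then $V=e\cdot\nabla\rho^\ep(0)+o(1)$ uniformly. The transposition $(x,x+e)$ changes $V$ by at most $C_\ep N^{-d-1}$. Replace $V$ by its even part under this transposition, and apply \eqref{odd}. This gives
\[
\big|\bE[(\eta(x+e)-\eta(x))V]\big|\le CN^{-1}\|V\|+C_\ep N^{-d-1}
\]
for each fixed $\zeta$. Multiplying by $Nk_0(x)$ and summing over $x$ gives $\|V\|^2\le C\|V\|+o(1)$.

\smallskip\noindent
\emph{Step 2. For every $K>0$,}
\begin{equation}\label{long}
\sup_{0\le h\le K}\|\rho^\ep(h\gamma)-\rho^\ep(0)\|\le C\sqrt\ep+o(1),
\end{equation}
\emph{with $C$ independent of $K$ and $\ep$.}

Put $a=\rho^\ep(\cdot+h\gamma)$, $b=\rho^\ep$ and $\Delta=a-b$, and let a dot denote $\gamma\cdot\nabla$. Taylor's formula gives $N\LL\rho^\ep=-\dv\mathcal J+o(1)$ uniformly. Each jump changes $\Delta(0)$ by at most $C_\ep N^{-d-1}$, and only $O(N^d)$ bonds affect it. So \eqref{stat} with $V=\Delta(0)^3$ yields
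\[
\bE\big[\Delta^2\,\dv\big(\mathcal J(\cdot+h\gamma)-\mathcal J\big)\big]=o(1).
\]
Integrate by parts using stationarity. By \eqref{tb} and Step 1,
\[
\big|\bE\big[2\Delta\dot\Delta\,(F(a)-F(b))\big]\big|\le C\sqrt\ep+o(1).
\]
Now $F(a)-F(b)=\Delta(1-a-b)$, and $\bE[\Delta^3\dot\Delta]=0$ by stationarity. Therefore
\[
\bE\big[2\Delta\dot\Delta\,(F(a)-F(b))\big]=\frac23\bE\big[\Delta^3(\dot a+\dot b)\big]=\frac43\bE[\Delta^3\dot a]=\frac13\frac d{dh}\bE\Delta^4 .
\]
Hence $\bE\Delta^4\le CK\sqrt\ep+o(1)$, uniformly for $0\le h\le K$. Apply this with $\ep'$ in place of $\ep$, and use \eqref{tb}. The left side of \eqref{long} is then at most $C\sqrt\ep+C(K\sqrt{\ep'})^{1/4}+o(1)$. Letting $\ep'\to0$ after $N\to\infty$ proves \eqref{long}.

\smallskip\noindent
\emph{Step 3. Conclusion.}

Let $\bar k=K^{-1}\int_0^Kk_{h\gamma}\,dh$. For small $\ep$ and large $N$, its support embeds in $\Lambda_N$, and
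\[
\sum_y\bar k(y)^2\le\|\bar k\|_\infty\le C\ep^{1-d}K^{-1}N^{-d}.
\]
For fixed $\zeta$, apply Lemma \ref{conc} to the vector $V=(\sum_y\bar k(y)\eta(x+y))_{x\in\Lambda_N}$. Since $d\ge2$, for $t\le T$,
\[
\av_x\E\Big|\sum_y\bar k(y)\big(\eta_t(x+y)-u^N(t,x+y)\big)\Big|^2\le\frac{C}{\ep^{d-1}K}.
\]
By \eqref{Pi}, $|\Pi y|\le C\ep+o(1)$ on the support of $\bar k$. We now combine Lemma \ref{block} (with $k$ uniform on the cube of side $\ell$, and $k'=k_0$), \eqref{long}, the last display, and \eqref{transl}. As $\tilde f$ is Lipschitz, the $\limsup$ in the statement is at most
\[
C_f\Big(\ell^{-d/2}+\sqrt\ep+(\ep^{d-1}K)^{-1/2}+\sup_{|h|\le C\ep}\|u_0(\cdot+h)-u_0\|_{L^1}\Big).
\]
Let $K\to\infty$, then $\ep\to0$, and finally $\ell\to\infty$.
\end{proof}

From now on we work along a subsequence given by Lemma \ref{compact}, and write $u(t)=S_tu_0$.

\begin{lem}\label{weak}
Property \textup{(S3)} holds.
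\end{lem}

\begin{proof}
For local $f$, define measures on $[0,T]\times\T^d$ by
\begin{gather*}
\langle[f]_N,G\rangle=\int_0^T\av_xG(t,\Pi x)\,\E\tau_xf(\eta_t)\,dt,\\
\langle\mathcal I_N,G\rangle=N^2\int_0^T\av_xG(t,\Pi x)\sum_{z\in\mathcal B}I_{x,x+z}(t)\,dt .
\end{gather*}
By Lemma \ref{loceq}, $[f]_N$ converges weakly to $\tilde f(u)$. By \eqref{Pi}, summation by parts, and integration by parts in time,
\begin{equation}\label{lims}
N[h-\tau_yh]_N\to-y^\perp\cdot\nabla'\tilde h(u),\qquad N[\LL g]_N\to0
\end{equation}
in distributions on $(0,T)\times\T^d$, for all local $h$ and $g$. By \eqref{dir}, we may assume that $\mathcal I_N$ converges weakly to a finite measure $\mathcal I$. Let $\iota\in L^1$ be the density of its absolutely continuous part.

Let $\phi$ be a flow. By \eqref{odd},
\[
|\langle N[\phi_z]_N,G\rangle|^2\le\langle\mathcal I_N,|G|\rangle\,\langle[\phi_z^2]_N,|G|\rangle .
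\]
So the measures $N[\phi_z]_N$ are bounded, and every limit point $\lambda$ satisfies $|\lambda|(B)^2\le\mathcal I(B)\int_B\|\phi\|_u^2$ for all Borel sets $B$. Thus $\lambda$ is absolutely continuous, and by Lebesgue differentiation its density satisfies
\begin{equation}\label{point}
|\lambda|\le\sqrt\iota\;\|\phi\|_{u}\qquad\text{almost everywhere.}
\end{equation}
Apply this to $\phi_{e_i}=\eta(0)-\eta(e_i)$ and use \eqref{lims}. We obtain $\nabla'u\in L^2((0,T)\times\T^d)$.

Now use \eqref{cell}. One corrector shows that, along a further subsequence, $N[W_i]_N$ converges in distributions to a function $j_i\in L^2$. By \eqref{lims}, \eqref{point} and the chain rule, every corrector for $W_i$ then gives
\begin{equation}\label{flux}
\Big|j_i+\sum_jB_j(u)\,\p_ju\Big|\le C\sqrt\iota\;\|\phi\|_u\qquad\text{almost everywhere.}
\end{equation}
This inequality is pointwise, so the corrector may be chosen according to the value of $u$. Indeed, Proposition \ref{propD} and the continuity of $\rho\mapsto\|\phi\|_\rho$ provide a countable family of correctors over which $\inf\|\phi\|_\rho=0$ for every $\rho\in(0,1)$. Outside one null set, \eqref{flux} holds for the whole family. Lemma \ref{gradient} then gives
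\[
j_i=-\sum_j\Big(2u\,\Sigma_{ij}+\frac{\kappa_{ij}(u)}{F(u)}\Big)\p_ju\qquad\text{almost everywhere on }\{0<u<1\}.
\]
On $\{u=0\}\cup\{u=1\}$ we have $\nabla'u=0$ almost everywhere, and $\|\phi\|_u=0$ because odd functions vanish on constant configurations. So $j_i=0$ there, and the formula remains valid if $\kappa/F$ is extended by $0$.

Take expectations in \eqref{taylor} with a time-dependent test function, and pass to the limit. With $j=(j_2,\dots,j_d)$ we find
\[
\p_tu+\p_1F(u)=\dv'\big(\Sigma\nabla'F(u)-j\big)=\dv'\Big(\Big(\Sigma+\frac{\kappa(u)}{F(u)}\Big)\nabla'u\Big).
\]
The right side equals $\sum_{i,j}\p_i\p_j\int_0^u(\Sigma+\kappa/F)_{ij}\,dc$, which depends only on the symmetric part of the matrix. Hence $\mathcal P(u)=0$.
\end{proof}

\begin{lem}\label{semigroup}
Property \textup{(S4)} holds.
\end{lem}

\begin{proof}
Fix $s\ge0$ and put $v_0=S_su_0$. Let $\xi_0$ be independent of the process $\eta$, with the product law associated with $v_0$. Couple $\xi_t$ with $\eta_{s+t}$. The function $d_N(t)=\E\av_x|\eta_{s+t}(x)-\xi_t(x)|$ is nonincreasing.

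On a cube without opposite discrepancies, the average of $|\eta-\xi|$ equals the absolute difference of the averages of $\eta$ and $\xi$. So Lemma \ref{order}, and Lemma \ref{loceq} applied to both processes, give
\[
\lim_N\int_0^\tau d_N(t)\,dt=\int_0^\tau\|S_{s+t}u_0-S_tv_0\|_{L^1}\,dt .
\]
By continuity in time, the right side is $o(\tau)$ as $\tau\to0$. For $0<\tau\le t$, we have
\[
\|S_{s+t}u_0-S_tv_0\|_{L^1}\le\limsup_Nd_N(t)\le\frac1\tau\lim_N\int_0^\tau d_N .
\]
Letting $\tau\to0$ proves the lemma.
\end{proof}

We can now finish the proof of Theorem \ref{main}. By Lemmas \ref{compact}, \ref{weak} and \ref{semigroup}, and Proposition \ref{semi}, every limit point of $u^N$ is a kinetic solution of \eqref{pde} with initial value $u_0$. By Proposition \ref{uniq} there is only one such solution, so the whole sequence converges. This is \eqref{m1}.

Lemma \ref{conc} with $\lambda=\|G\|_\infty/|\Lambda_N|$ bounds the variance of $\av_xG(\Pi x)\eta_t(x)$ by $C\|G\|_\infty^2N^{1-d}$ for $t\le T$. Together with \eqref{m1}, this gives \eqref{m2}. Finally, \eqref{m3} follows from Lemma \ref{loceq}, \eqref{m1} and the uniform continuity of $G$. \qed

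\end{document}
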